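\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{ldl}{Lemma on the logarithmic derivative}
\numberwithin{equation}{section}

\title{\bf An elementary proof of the Second Main Theorem\\
for a generic hypersurface of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huynh, Vu and Xie proved that an algebraically nondegenerate entire curve $f\colon\C\to\PP^n(\C)$ and a generic hypersurface $D$ of degree $d\geq 15(5n+1)n^n$ satisfy
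\[
T_f(r)\leq N_f^{[1]}(r,D)+O\big(\log T_f(r)\big)+\delta\log r
\]
for every $\delta>0$ and all $r$ outside a set of finite measure. We give a short proof that relies only on elementary algebra, Jensen's formula and the lemma on the logarithmic derivative. Its main step is a dimension count, which yields a polynomial of low degree vanishing to high order on the jets of $D$. The proof works for all $d\geq128n^4$. With a higher truncation level, it gives the coefficient $d-O(n^3\log^2d)$ in front of $T_f(r)$.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Nevanlinna theory, Second Main Theorem, entire curve, auxiliary polynomial, slanted vector field

\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32H30, 32A22, 30D35, 32Q45

\section{Introduction and the main result}

We begin by fixing notation. Let $f\colon\C\to\PP^n(\C)$ be a nonconstant holomorphic map. We use the same letter for a reduced representation $f=(f_0,\dots,f_n)$, and put $\|f\|=\max_i|f_i|$. Let $D=\{G=0\}$ be a hypersurface of degree $d$ which does not contain $f(\C)$. The \textsl{order function} of $f$ and its \textsl{counting function truncated at level} $k$ are
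\[
T_f(r)=\int_0^{2\pi}\log\|f(re^{i\theta})\|\,\frac{d\theta}{2\pi},
\qquad
N_f^{[k]}(r,D)=\int_1^r\sum_{|\zeta|<t}\min\{k,\ord_\zeta G(f)\}\,\frac{dt}{t}.
\]
Clearly $N_f^{[k]}(r,D)\leq k\,N_f^{[1]}(r,D)$. We write $S_f(r)$ for any error term with the following property: there is a constant $C$ such that, for each $\delta>0$,
\[
S_f(r)\leq C\log T_f(r)+\delta\log r
\]
outside a set of radii of finite Lebesgue measure, which may depend on $\delta$. The curve $f$ is \textsl{algebraically nondegenerate} if its image is Zariski dense. A statement holds for \textsl{generic} $D$ if it holds on a nonempty Zariski open set of hypersurfaces of degree $d$. This set is always independent of $f$.

By the First Main Theorem, every counting function is at most $d\,T_f(r)+O(1)$. A Second Main Theorem is a bound in the opposite direction. The model is Cartan's inequality \cite{Cartan}
\[
(q-n-1)\,T_f(r)\leq\sum_{i=1}^qN_f^{[n]}(r,H_i)+S_f(r)
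\]
for hyperplanes $H_1,\dots,H_q$ in general position and a curve contained in no hyperplane. For $n=1$ this is Nevanlinna's theorem. Ru \cite{Ru} obtained an analogue without truncation for $q\geq n+2$ hypersurfaces. For abelian and semi-abelian varieties, the works of Noguchi--Winkelmann--Yamanoi \cite{NWY1,NWY2} and Yamanoi \cite{Yamanoi} treat a single divisor and reach truncation level one.

For a single generic hypersurface of $\PP^n(\C)$, Huynh, Vu and Xie \cite{HVX} proved the Main Theorem below. They follow the strategy of Siu \cite{Siu04,Siu15} and Diverio--Merker--Rousseau \cite{DMR}, and their argument rests on two theorems of Darondeau. The first \cite{Dar1} provides logarithmic jet differentials, by Morse inequalities and an intersection computation on the Demailly tower. The second \cite{Dar2} provides slanted vector fields on the logarithmic jet space of the universal hypersurface.

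Brotbek and Deng \cite{BD} later used logarithmic Wronskians to remove the nondegeneracy assumption, in higher degree. For the degeneracy of entire curves lying \textsl{in} a generic hypersurface, B\'erczi--Kirwan \cite{BK} and Cadorel \cite{Cadorel} obtained polynomial degree bounds, again by Morse inequalities. Much more is known in dimension two: generic plane curves of degree at least $11$ are treated in \cite{HHMX,CHLX}, and a recent preprint of Guo, Hou and Xie \cite{GHX} gives the sharp Second Main Theorem on surfaces, with error term $o(T_f(r))$.

The purpose of this note is to give a direct proof of the theorem of \cite{HVX} in every dimension. The last sentence of the following statement is a by-product.

\begin{mainthm}
Let $D\subset\PP^n(\C)$ be a generic hypersurface of degree $d\geq15(5n+1)n^n$. Then every algebraically nondegenerate entire curve $f\colon\C\to\PP^n(\C)$ satisfies
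\[
T_f(r)\leq N_f^{[1]}(r,D)+S_f(r).
\]
For $n\geq2$, it is enough to assume that
\[
d\geq d_n:=32n^2(n-1)(4n-3)+8(n-1).
\]
\end{mainthm}

The case $n=1$ is contained in Nevanlinna's theorem, so we assume $n\geq2$ from now on.

The proof takes place in a polynomial ring. We look for a polynomial in a curve and its first $k$ derivatives which has low degree and vanishes to high order on the jets of curves lying in $D$. Such a polynomial exists because a certain linear system has more unknowns than equations (Lemma~\ref{lem:count}). Three explicit families of derivations make it nonzero along $f$ (Proposition~\ref{pro:fields}), and Jensen's formula then gives the inequality (Theorem~\ref{thm:smt}). Logarithmic jet bundles, jet towers, Morse inequalities, intersection theory and the semicontinuity theorem are not needed.

Several of the ideas are borrowed. Bounding the contact of the jets of $f$ with the jets of $D$ by an auxiliary section is the method of \cite{NWY1,NWY2,Yamanoi}. Producing an auxiliary polynomial by counting goes back to Thue and Siegel. Siu--Yeung \cite{SY} and Siu \cite{Siu15} constructed jet differentials in this way, from other linear conditions, and an auxiliary polynomial combined with Jensen's formula is also the first step of \cite{GHX}. Slanted vector fields are due to Siu \cite{Siu04} and were developed in \cite{Paun,Rousseau,Merker,Dar2}. Ours are a variant of these, and we use them to lower a vanishing order exactly as in \cite{DMR,HVX}. What this note adds is the count of Lemma~\ref{lem:count}, which replaces \cite{Dar1}, and the short construction in Proposition~\ref{pro:fields}, which replaces \cite{Dar2}. The classical facts from Nevanlinna theory that we use can be found in \cite{NW}.

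\section{Polynomials on jet spaces}

Fix an integer $k\geq1$. For an integral domain $K\supset\C$ and variables $x=(x_1,\dots,x_n)$, put
\[
K\{x\}:=K\big[x_i^{(j)}:1\leq i\leq n,\ 0\leq j\leq k\big],\qquad x_i^{(0)}=x_i.
\]
The \textsl{degree} of $Q\in K\{x\}$ means its degree in $x_1,\dots,x_n$ alone. Its \textsl{weight} is the largest weight of its monomials, where $x_i^{(j)}$ has weight $j$. When $K=\C$, we can evaluate $Q$ on the jet $j_ku=(u,u',\dots,u^{(k)})$ of an $n$-tuple $u$ of meromorphic functions.

For $F\in K[x]$, the chain rule defines $F^{(0)}=F,\,F^{(1)},\dots,F^{(k)}\in K\{x\}$. Equivalently,
\begin{equation}\label{eq:taylor}
F(\gamma(t))\equiv\sum_{j=0}^kF^{(j)}\frac{t^j}{j!}\pmod{t^{k+1}},
\qquad\text{where}\quad
\gamma(t):=\sum_{j=0}^kx^{(j)}\frac{t^j}{j!}.
\end{equation}
The ideal $I_F:=(F^{(0)},\dots,F^{(k)})$ defines the $k$-jets of the hypersurface $\{F=0\}$. We write $\partial_i=\partial/\partial x_i$, and for $m\geq1$ we set
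\[
J_F^m:=\big\{Q\in K\{x\}:\ (\partial_nF)^M\,Q\in I_F^m\ \text{ for some }M\geq0\big\}.
\]
Thus the elements of $J_F^m$ vanish to order $m$ along these jets, at least where $\partial_nF\neq0$. They will be our auxiliary polynomials. The following form of implicit differentiation is used in both of the next sections. It holds for any number of variables.

\begin{lem}\label{lem:elim}
Let $K$ be a field, let $F\in K[x]$ have degree $d$, and suppose that $\Phi:=\partial_iF\neq0$. Every $Q\in K\{x\}$ has a unique expansion
\[
Q=\sum_{\mu,\beta}c_{\mu,\beta}\;\mu\;\big(F^{(1)}\big)^{\beta_1}\cdots\big(F^{(k)}\big)^{\beta_k},
\qquad c_{\mu,\beta}\in K[x,1/\Phi],
\]
where $\beta\in\N^k$ and $\mu$ runs over the monomials in the $x_l^{(j)}$ with $l\neq i$ and $j\geq1$. Moreover:
\begin{itemize}
\item[\rm(i)] $\Phi^MQ\in I_F^m$ for some $M$ if and only if $F^{m-|\beta|}$ divides $c_{\mu,\beta}$ in $K[x,1/\Phi]$ whenever $|\beta|<m$.
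\item[\rm(ii)] If $Q$ has degree $\leq A$ and weight $\leq w$, then only monomials $\mu$ of weight $\leq w$ occur, and each $\Phi^{2w}c_{\mu,\beta}$ is a polynomial of degree $\leq A+2wd$.
\end{itemize}
\end{lem}

\begin{proof}
For $1\leq j\leq k$, the chain rule gives
\begin{equation}\label{eq:chain}
\Phi\,x_i^{(j)}=F^{(j)}-\sum_{l\neq i}\partial_lF\,x_l^{(j)}-E_j.
\end{equation}
Here $E_j$ is a sum of terms $h\,x_{l_1}^{(j_1)}\cdots x_{l_p}^{(j_p)}$, with $h\in K[x]$ of degree $\leq d$, with $p\geq2$, and with positive orders $j_1+\dots+j_p=j$. Over $K[x,1/\Phi]$, replacing the $x_i^{(j)}$ by the $F^{(j)}$ is therefore an invertible triangular change of variables. This gives the expansion. It also gives (i), since $I_F$ is generated by $F$ and $k$ of the new variables.

For (ii), put $\mathcal{R}_\nu=\{h/\Phi^\nu:h\in K[x],\ \deg h\leq\nu d\}$. These spaces increase with $\nu$, and $\mathcal{R}_\nu\mathcal{R}_{\nu'}\subset\mathcal{R}_{\nu+\nu'}$. Give $F^{(j)}$ the weight $j$. We claim that for $j\geq1$ the expansion of $x_l^{(j)}$ has weight $j$ and coefficients in $\mathcal{R}_{2j-1}$. This is clear for $l\neq i$. For $l=i$ it follows from \eqref{eq:chain} by induction on $j$, because each product of derivatives in $E_j$ has coefficients in $\mathcal{R}_{2j-p}\subset\mathcal{R}_{2j-2}$, while $h/\Phi\in\mathcal{R}_1$ whenever $\deg h\leq d$. Hence a monomial of weight $\leq w$ in the derivatives has coefficients in $\mathcal{R}_{2w}$, and (ii) follows.
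\end{proof}

\section{Second Main Theorem for an auxiliary polynomial}

Let $z=(z_0,\dots,z_n)$ be homogeneous coordinates and let $x_i=z_i/z_0$. A hypersurface $D=\{G=0\}$ has the affine equation $F(x)=G(1,x)$. An entire curve $f$ with $f_0\not\equiv0$ has the affine coordinates
\[
u=(f_1/f_0,\dots,f_n/f_0).
\]
We need the following classical estimate, in which $T_h$ denotes the order function of $h\colon\C\to\PP^1(\C)$; see \cite{NW}.

\begin{ldl}
Let $h\not\equiv0$ be a meromorphic function on $\C$ and let $j\geq1$. There is a constant $C$ such that, for each $\delta>0$ and all $r$ outside a set of finite measure,
\[
\int_0^{2\pi}\log^+\Big|\frac{h^{(j)}}{h}(re^{i\theta})\Big|\,\frac{d\theta}{2\pi}\leq C\log^+T_h(r)+\delta\log r.
\]
\end{ldl}

The next statement plays the role of \cite[Theorem 3.1]{HVX}, with $Q/F^m$ as the logarithmic jet differential.

\begin{thm}\label{thm:smt}
Let $D$ be a smooth hypersurface of degree $d\geq2$, and let $Q\in J_F^m\subset\C\{x\}$ have degree $\leq A$ and weight $\leq w$, where $A,w\in\N$. Let $f$ be a nonconstant entire curve not contained in $D\cup\{z_0=0\}$. If $Q(j_ku)\not\equiv0$, then
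\[
\Big(d-\frac{A+2w}{m}\Big)\,T_f(r)\leq N_f^{[k]}(r,D)+S_f(r).
\]
\end{thm}

\begin{proof}
We first homogenize $Q$. Put $e=A+2w$. The derivative $(z_i/z_0)^{(j)}$ is a form of total degree $j+1$ divided by $z_0^{j+1}$, and $j+1\leq2j$ for $j\geq1$. Hence
\[
P:=z_0^{e}\,Q\big(j_k(z_1/z_0,\dots,z_n/z_0)\big)
\]
belongs to $\C\{z\}$ and is homogeneous of total degree $e$ in all the variables $z_i^{(j)}$. The substitution $x_i=z_i/z_0$ sends $F^{(j)}$ to $(G/z_0^d)^{(j)}\in I_G[1/z_0]$, and it sends $\partial_nF$ to $\partial_nG/z_0^{d-1}$. So $(z_0\,\partial_nG)^MP\in I_G^m$ for some $M$.

Since $D$ is smooth and $n,d\geq2$, the form $G$ is irreducible, and its partial derivatives are nonzero and have no common zero in $\C^{n+1}\setminus\{0\}$. In particular $G$ is coprime to $z_0\,\partial_nG$. The factor $(z_0\,\partial_nG)^M$ therefore does not affect the divisibility conditions of Lemma~\ref{lem:elim}(i), applied to $G$ and any index $i$. After enlarging $M$, we obtain identities
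\begin{equation}\label{eq:identity}
(\partial_iG)^M\,P=\sum_{\beta_0+\dots+\beta_k=m}B_{i,\beta}\,\big(G^{(0)}\big)^{\beta_0}\cdots\big(G^{(k)}\big)^{\beta_k}
\qquad(0\leq i\leq n)
\end{equation}
with $B_{i,\beta}\in\C\{z\}$. We use them to bound the poles and the size of the meromorphic function
\[
\psi:=\frac{P(j_kf)}{G(f)^m}=\frac{f_0^e\,Q(j_ku)}{G(f)^m}\not\equiv0.
\]

Given $\zeta\in\C$, choose $i$ with $\partial_iG(f(\zeta))\neq0$. For $j\leq k$, the quotient $G(f)^{(j)}/G(f)$ has a pole of order at most $\min\{k,\ord_\zeta G(f)\}$ at $\zeta$. By \eqref{eq:identity}, the pole order of $\psi$ at $\zeta$ is at most $m$ times this number. Jensen's formula gives
\begin{equation}\label{eq:lower}
\int_0^{2\pi}\log|\psi(re^{i\theta})|\,\frac{d\theta}{2\pi}\geq-m\,N_f^{[k]}(r,D)-O(1).
\end{equation}

Next let $\Lambda\geq1$ be the maximum of the functions $|h^{(j)}/h|$, where $0\leq j\leq k$ and $h$ is either $F(u)$ or one of the $u_i\not\equiv0$. Each such $h$ has $T_h(r)\leq d\,T_f(r)+O(1)$. By the lemma on the logarithmic derivative, the mean of $\log\Lambda$ over $|\zeta|=r$ is $S_f(r)$.

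Put $\tilde u=(1,u)$. For $\zeta$ outside a discrete set, evaluate \eqref{eq:identity} at the point
\[
y=j_k\tilde u(\zeta)\big/\|\tilde u(\zeta)\|.
\]
All coordinates of $y$ are bounded by $\Lambda(\zeta)$. Its component of order zero has norm one, so $\max_i|\partial_iG(y)|$ is bounded below by a positive constant. Finally $|G^{(j)}(y)|\leq\Lambda(\zeta)\,|G(y)|$, because every $G^{(j)}$ is homogeneous of total degree $d$. It follows that $|P(y)|\leq C\Lambda^C|G(y)|^m$ with $C$ independent of $\zeta$. Since $|P(y)|=|P(j_kf)|/\|f\|^e$ and $|G(y)|=|G(f)|/\|f\|^d$, this says that $|\psi|\leq C\Lambda^C\|f\|^{e-md}$. Hence
\begin{equation}\label{eq:upper}
\int_0^{2\pi}\log|\psi(re^{i\theta})|\,\frac{d\theta}{2\pi}\leq(e-md)\,T_f(r)+S_f(r).
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper} proves the theorem.
\end{proof}

\section{Existence of auxiliary polynomials}

It remains to find a polynomial to which Theorem~\ref{thm:smt} applies.

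\begin{thm}\label{thm:exist}
Let $k,b,d$ be positive integers and let $a$ be a positive rational number such that
\begin{equation}\label{eq:cond}
(k+1)\,a^n\Big(\frac{b}{nk}\Big)^k>n\,(2b+1)^{n-1}d^{\,n}.
\end{equation}
Assume also that $k<d$ and $a\leq d$. Then there is an integer $m\geq1$, with $am\in\N$, which has the following property. For a generic hypersurface $D$ of degree $d$ and every algebraically nondegenerate entire curve $f$, some $Q\in J_F^m$ of degree $\leq(a+2kb)m$ and weight $\leq bm$ satisfies $Q(j_ku)\not\equiv0$.
\end{thm}

For the proof we treat all hypersurfaces at once. Let $s=(s_\alpha)_{|\alpha|\leq d}$ be indeterminates, and put
\[
\mathcal{F}(X)=\sum_{|\alpha|\leq d}s_\alpha X^\alpha,\qquad X=(X_1,\dots,X_n).
\]
We work in $R=\C[s]\{x\}$, the ring of polynomial functions of $(s,x,x^{(1)},\dots,x^{(k)})$, with its ideals $I_{\mathcal{F}}$ and $J_{\mathcal{F}}^m$. The variables $s$ count neither for the degree nor for the weight.

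\begin{pro}\label{pro:fields}
If $k<d$, there is a finite set $\mathcal{V}$ of $\C[x]$-linear derivations of $R$ such that:
\begin{itemize}
\item[\rm(i)] each $v\in\mathcal{V}$ maps $J_{\mathcal{F}}^m$ into itself, for every $m$;
\item[\rm(ii)] each $v\in\mathcal{V}$ raises the degree by at most $2k$ and does not raise the weight;
\item[\rm(iii)] at every point where $\mathcal{F}(x)\neq0$ and $x^{(1)}\neq0$, the vector fields $v\in\mathcal{V}$ span the tangent space of the affine subspace $\{x=\mathrm{const}\}$.
\end{itemize}
\end{pro}

\begin{proof}
A $\C[x]$-linear derivation $v$ is specified by an arbitrary choice of
\[
\dot{\mathcal{F}}(X):=\sum_{|\alpha|\leq d}v(s_\alpha)X^\alpha
\qquad\text{and}\qquad
\dot\gamma(t):=\sum_{j=1}^kv(x^{(j)})\frac{t^j}{j!}.
\]
Applying $v$ to \eqref{eq:taylor} gives
\begin{equation}\label{eq:variation}
\sum_{j=0}^kv\big(\mathcal{F}^{(j)}\big)\frac{t^j}{j!}\equiv\dot{\mathcal{F}}(\gamma)+\sum_{i=1}^n\partial_i\mathcal{F}(\gamma)\,\dot\gamma_i\pmod{t^{k+1}}.
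\end{equation}

Let $H\in\C[s][X]$ have degree $\leq d$ in $X$, and let $\lambda\in\N^n$ with $|\lambda|\leq k$. There is a polynomial $[H]_\lambda\in\C[s][X,x]$, of degree $\leq d$ in $X$ and $\leq2k$ in $x$, such that
\[
[H]_\lambda\equiv(X-x)^\lambda H\pmod{(X_1-x_1,\dots,X_n-x_n)^{k+1}}.
\]
Indeed, write each monomial of $H$ as $X^{\alpha'}X^{\alpha''}$ with $|\alpha'|\leq d-k$ and $|\alpha''|\leq k$, and replace $(X-x)^\lambda X^{\alpha''}$ by its Taylor polynomial of order $k$ at $X=x$. That Taylor polynomial has degree $\leq k$ in $X$ and total degree $\leq2k$ in $(X,x)$.

Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\C^n$. We take for $\mathcal{V}$ the three families
\[
\begin{array}{lll}
\dot{\mathcal{F}}=X^\alpha(X-x)^\lambda,\quad&\dot\gamma=0&(|\lambda|=k+1,\ |\alpha|\leq d-k-1),\\[3pt]
\dot{\mathcal{F}}=[\mathcal{F}]_\lambda,&\dot\gamma=0&(0\leq|\lambda|\leq k),\\[3pt]
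\dot{\mathcal{F}}=-[\partial_i\mathcal{F}]_\lambda,&\dot\gamma=(\gamma-x)^\lambda\,\varepsilon_i\bmod t^{k+1}\quad&(1\leq|\lambda|\leq k,\ 1\leq i\leq n).
\end{array}
\]

(i) As $t$ divides $\gamma-x$, the right-hand side of \eqref{eq:variation} is $0$ for the first and third families, and it is $(\gamma-x)^\lambda\mathcal{F}(\gamma)$ for the second. So $v$ preserves $I_{\mathcal{F}}$, and hence $I_{\mathcal{F}}^m$. With $\Phi=\partial_n\mathcal{F}(x)$, the identity $\Phi^{M+1}v(Q)=\Phi\,v(\Phi^MQ)-M\,v(\Phi)\,\Phi^MQ$ shows that $v$ preserves $J_{\mathcal{F}}^m$.

(ii) Each $v(s_\alpha)$ has degree $\leq2k$ and involves no derivatives. Each $v(x_i^{(j)})$ has weight $\leq j$ and does not involve $x_1,\dots,x_n$.

(iii) Fix such a point. In the first family, $\dot{\mathcal{F}}$ spans the polynomials of degree $\leq d$ that vanish to order $k+1$ at $x$. The second family spans the quotient by these, because $\mathcal{F}(x)\neq0$. Together they give all the directions $\partial/\partial s_\alpha$. Now choose $l$ with $x_l^{(1)}\neq0$. The powers $(\gamma_l-x_l)^j$, $1\leq j\leq k$, form a basis of $t\,\C[t]/(t^{k+1})$, so the third family gives the remaining directions.
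\end{proof}

We now come to the count. A jet of $D$ has $k$ fewer free derivatives than a jet of $\C^n$, which gains a factor of order $b^k$. Eliminating these derivatives raises the degree by an amount proportional to $b$. On a hypersurface this costs only a factor of order $b^{n-1}$.

\begin{lem}\label{lem:count}
Under the assumptions of Theorem~\ref{thm:exist}, for every large $m$ with $am\in\N$, the ideal $J_{\mathcal{F}}^m\subset R$ contains a nonzero polynomial of degree $\leq am$ and weight $\leq bm$.
\end{lem}

\begin{proof}
It is enough to find such a polynomial $Q$ over the field $K=\C(s)$, since we can then clear denominators in $Q$ and in a relation $\Phi^MQ\in I_{\mathcal{F}}^m$, where $\Phi=\partial_n\mathcal{F}(x)$.

Let $W_q$ be the number of monomials of weight $\leq bm$ in the $x_i^{(j)}$ with $1\leq i\leq q$ and $1\leq j\leq k$. It is the number of lattice points in a dilated simplex, so
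\[
W_q\sim\frac{(bm)^{qk}}{(qk)!\,(k!)^q}\qquad(m\to\infty).
\]
The polynomials $Q\in K\{x\}$ of degree $\leq am$ and weight $\leq bm$ form a vector space of dimension
\[
U=\binom{am+n}{n}\,W_n.
\]

Expand $Q$ as in Lemma~\ref{lem:elim} with $i=n$, and put $L=(2b+1)dm$. By part (ii) of that lemma, each $\Phi^{2bm}c_{\mu,\beta}$ is a polynomial of degree $\leq am+2bmd\leq L$, and $\mu$ ranges over a set of $W_{n-1}$ monomials. These polynomials depend linearly on $Q$. By part (i), it suffices to make $\Phi^{2bm}c_{\mu,\beta}$ divisible by $\mathcal{F}(x)^{m-|\beta|}$ whenever $|\beta|<m$.

Among the polynomials of degree $\leq L$, the multiples of $\mathcal{F}(x)^p$, for $p\leq m$, have codimension
\[
\binom{L+n}{n}-\binom{L-pd+n}{n}\leq p\,d\binom{L+n-1}{n-1}.
\]
Moreover $\sum_{\beta\in\N^k,\,|\beta|<m}(m-|\beta|)=\binom{m+k}{k+1}$, because both sides count the points of $\N^{k+1}$ with coordinate sum less than $m$. So the number of linear conditions on $Q$ is at most
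\[
E=\binom{m+k}{k+1}\,d\,\binom{L+n-1}{n-1}\,W_{n-1}.
\]
Both $U$ and $E$ grow like $m^{n(k+1)}$, and
\[
\lim_{m\to\infty}\frac UE=\frac{(k+1)\,a^n\,b^k}{n\,(2b+1)^{n-1}d^{\,n}}\cdot\frac{(nk-k)!}{(nk)!}.
\]
The last factor is at least $(nk)^{-k}$, so the limit exceeds $1$ by \eqref{eq:cond}. For large $m$ there is therefore a nonzero solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Fix $m$ and $Q_0\in J_{\mathcal{F}}^m$ as in Lemma~\ref{lem:count}. View $Q_0$ as a polynomial in $x^{(1)},\dots,x^{(k)}$, and let $\rho(s,x)$ be one of its nonzero coefficients. The genericity condition is that $D$ be smooth and have an affine equation $F$ whose coefficient vector $s^0$ satisfies $\rho(s^0,\cdot)\not\equiv0$. Put
\begin{equation}\label{eq:Z}
Z=D\cup\{z_0=0\}\cup\{x\in\C^n:\rho(s^0,x)=0\}.
\end{equation}

Since $f$ is nonconstant and is not contained in the hypersurface $Z$, there is $\zeta\in\C$ with $f(\zeta)\notin Z$ and $u'(\zeta)\neq0$. Consider the point $p=(s^0,j_ku(\zeta))$ of the affine space $\Sigma=\{x=u(\zeta)\}$. On $\Sigma\cap\{s=s^0\}$, the function $Q_0$ is a nonzero polynomial of total degree $\leq bm$. So the vanishing order $\ell$ of $Q_0|_\Sigma$ at $p$ is at most $bm$.

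The fields of Proposition~\ref{pro:fields} are tangent to $\Sigma$ and span its tangent space at $p$. If $\ell>0$, the lowest homogeneous part of $Q_0|_\Sigma$ at $p$ thus has a nonzero derivative in the direction $v(p)$ for some $v\in\mathcal{V}$. Then $v(Q_0)|_\Sigma$ has order exactly $\ell-1$ at $p$. Repeating this, we find $v_1,\dots,v_\ell\in\mathcal{V}$ such that $v_\ell\cdots v_1(Q_0)$ does not vanish at $p$. By Proposition~\ref{pro:fields}, this polynomial lies in $J_{\mathcal{F}}^m$, has weight $\leq bm$, and has degree $\leq am+2k\ell\leq(a+2kb)m$. Setting $s=s^0$ gives the required $Q$.
\end{proof}

\begin{cor}\label{cor:general}
Let $k,b,d$ be positive integers and let $a$ be a positive rational number satisfying \eqref{eq:cond}. For a generic hypersurface $D$ of degree $d$, every algebraically nondegenerate entire curve satisfies
\[
\big(d-a-2(k+1)b\big)\,T_f(r)\leq N_f^{[k]}(r,D)+S_f(r).
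\]
\end{cor}

\begin{proof}
We may assume that the coefficient on the left is positive, so that $k<d$ and $a\leq d$. Apply Theorem~\ref{thm:smt} to the polynomial given by Theorem~\ref{thm:exist}, with $A=(a+2kb)m$ and $w=bm$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take
\[
k=4(n-1),\qquad b=2n^2k,\qquad a=d/2.
\]
Condition \eqref{eq:cond} becomes $(4n-3)(16n^4)^{n-1}>2n\,(4b+2)^{n-1}$. It holds because $4n-3>2n$ and $16n^4\geq32n^2(n-1)+2=4b+2$. Corollary~\ref{cor:general} gives
\[
\Big(\frac d2-2(k+1)b\Big)\,T_f(r)\leq k\,N_f^{[1]}(r,D)+S_f(r).
\]
The coefficient on the left is at least $k$ as soon as $d\geq4(k+1)b+2k=d_n$. Finally, $d_n\leq15(5n+1)n^n$ for all $n\geq2$. Indeed $d_2=648\leq660$ and $d_3=5200\leq6480$, while for $n\geq4$ we have $d_n<128n^4<15(5n+1)n^n$.
\end{proof}

Other choices of the parameters give coefficients asymptotic to $d$. They may be compared with the value $d-n-1$ in Griffiths' conjecture.

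\begin{cor}
Let $D\subset\PP^n(\C)$ be a generic hypersurface of degree $d\geq2$, and let $f$ be an algebraically nondegenerate entire curve. Then
\[
\Big(d-(2n+5)\big\lceil(n^2d)^{n/(n+1)}\big\rceil\Big)\,T_f(r)\leq N_f^{[n]}(r,D)+S_f(r),
\]
and, with $k=\lceil n\log d\rceil$,
\[
\big(d-6n(k+1)^2\big)\,T_f(r)\leq N_f^{[k]}(r,D)+S_f(r).
\]
In particular, the inequality of the Main Theorem holds for $n\geq2$ and $d\geq Cn^3\log^2n$, where $C$ is an absolute constant.
\end{cor}

\begin{proof}
For the first estimate, apply Corollary~\ref{cor:general} with $k=n$, $b=\lceil(n^2d)^{n/(n+1)}\rceil$ and $a=3b$. Condition \eqref{eq:cond} follows from $a\geq2b+1$ and $b^{n+1}\geq(n^2d)^n$. For the second, take $k=\lceil n\log d\rceil$, $b=3nk$ and $a=2b+1$. Condition \eqref{eq:cond} follows from $3^k\geq d^n$ and $a>n$, and we have $a+2(k+1)b=1+6nk(k+2)\leq6n(k+1)^2$. The last assertion holds because $d-6n(k+1)^2\geq k$ once $d/\log^2d$ exceeds a suitable absolute multiple of $n^3$.
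\end{proof}

Nondegeneracy was used only to ensure that $f$ is nonconstant and is not contained in the hypersurface $Z$ of \eqref{eq:Z}. For $n\geq2$, each of the estimates above therefore holds for all nonconstant entire curves not contained in a fixed hypersurface, which depends on $D$ and on the parameters but not on the curve.

\end{document}
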